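\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bB}{{\mathcal B}}
\newcommand{\dD}{{\mathcal D}}

\begin{document}
\title[The cubical upper bound problem]
{The upper bound problem for cubical polytopes and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kalai's cubical upper bound conjecture is shown to fail for convex polytopes in every dimension $d \ge 7$. The conjecture allows a cubical polytope with $N$ vertices at most $\frac12 N \log_2 N$ edges; examples of dimension $O(\log N)$ with $\Omega(N^{9/8})$ edges are constructed. For cubical spheres of any fixed dimension at least three, the largest possible number of facets is shown to have order $N^2$, and this order is attained by shellable spheres.
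\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

One of the first questions to ask about a class of polytopes or spheres is how many faces its members can have, given their dimension and number of vertices. In the simplicial case, the upper bound theorems of McMullen and Stanley show that neighborly polytopes are extremal, both among polytopes and among spheres \cite{StaCCA}.

Much less is known for cubical complexes. Adin \cite{Ad96} encoded their face numbers in a cubical $h$-vector, which is nonnegative in the shellable case. Athanasiadis \cite{Ath21} expressed the $h$-polynomial of the barycentric subdivision in terms of this vector and deduced that it is real-rooted for shellable cubical complexes, a property now known to fail for general polytopes \cite{FFP26}. These results leave open which face numbers actually occur. This paper addresses the upper bound problem, which goes back to Jockusch \cite{Jo93}.

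A cubical $d$-polytope with $2^n$ vertices is \emph{neighborly} if it has the $(\lfloor d/2 \rfloor - 1)$-skeleton of the $n$-cube. Spheres with this property were constructed by Babson, Billera and Chan \cite{BBC97}, and polytopes by Joswig and Ziegler \cite{JZ00}. Kalai's cubical upper bound conjecture (see \cite{BBC97, JZ00}) asserts that they maximize all face numbers, for the given dimension and number of vertices. In particular, for $d \ge 4$ it predicts at most $n2^{n-1}$ edges.

For spheres, the conjecture was refuted in \cite{JZ00} by a $3$-sphere with $64$ vertices. More recently, Avvakumov and Hubard \cite{AH25} found cubical spheres with $N$ vertices and $\Omega(N^{5/4})$ facets, against an elementary upper bound of $O(N^2)$. To our knowledge, two problems have remained open: whether the conjecture holds for convex polytopes, and what the correct order of growth is for spheres. We answer both.

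\begin{theorem} \label{thm:poly}
The cubical upper bound conjecture fails for polytopes in every dimension $d \ge 7$. More precisely, let $E(d,n)$ be the largest number of edges of a cubical $d$-polytope with $2^n$ vertices.
\begin{itemize}
\item[{\rm (a)}] For fixed $d \ge 7$ and $n \to \infty$, we have $E(d,n) \ge (\frac65 - o(1)) \, n2^{n-1}$.
\item[{\rm (b)}] For fixed $d \ge 10$ and $n \to \infty$, we have $E(d,n) = \Omega(n^{\lfloor (d-2)/4 \rfloor} 2^n)$.
\item[{\rm (c)}] For every $k \ge 2$, we have $E(2k+2, 8k+6) \ge 2^{9k+3}$.
\end{itemize}
\end{theorem}

Part (c) gives cubical polytopes with $N$ vertices and more than $N^{9/8}/14$ edges, for arbitrarily large $N$.

\begin{theorem} \label{thm:sphere}
For fixed $d \ge 3$ and $1 \le j \le d$, the largest number of $j$-dimensional faces of a cubical $d$-sphere with at most $N$ vertices is $\Theta(N^2)$. This order is attained, for all $j$ simultaneously, by shellable spheres.
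\end{theorem}

The polytopes are constructed in Section~\ref{sec:poly} from piecewise linear convex functions. We first divide Euclidean space into regions, each of which is close to a half-infinite prism over a given product $\Pi_1 \times \Pi_2$ of polytopes. This is a dual form of the deformed cube construction used in \cite{JZ00}. We then subdivide every region so that the new pieces are adjacent according to the complete bipartite graph on the vertices of $\Pi_1$ and $\Pi_2$. That graph is repeated in many parallel layers, until it accounts for almost all pieces. The idea of repeating a dense complex in parallel layers also underlies \cite{AH25}.

The spheres are constructed in Section~\ref{sec:sphere}. Eight cycles of different lengths, drawn on a quadrangulated surface, are turned against each other like gears by attaching cubes which add no new vertices. This can go on for quadratically many steps before a pair of vertices is reused.

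\section{Cubical complexes and convex functions}
\label{sec:pre}

This section fixes terminology and collects the standard facts which we use. General references are \cite{Zi95} and \cite[Section~4.7]{OM}. We write $I = [0,1]$ and denote by $f_j$ the number of $j$-dimensional faces.

\subsection{Cubical complexes}
A \emph{cubical complex} is a finite regular cell complex in which every cell is a combinatorial cube and any two cells meet in a common, possibly empty, face. The last condition, the \emph{intersection property}, is not imposed in \cite{Ath21} but is part of the upper bound problem. It implies that a face is determined by any pair of its antipodal vertices. Hence
\begin{equation} \label{eq:upper}
\sum_{j \ge 1} 2^{j-1} f_j \ \le \ \binom{f_0}{2}.
\end{equation}

A polytope is \emph{cubical} if all its proper faces are combinatorial cubes. To \emph{cap} a cubical $d$-polytope \cite{Jo93}, one erects a low pyramid on a facet and cuts off the apex. For $d \ge 3$, the result is a cubical polytope which has $2^{d-1}$ more vertices and retains all the old edges.

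\subsection{Shellability}
\label{sec:shell}
An ordering of the facets of a pure cubical complex is a \emph{shelling} if every cube after the first meets the union of its predecessors in a union of facets of that cube which either
\begin{itemize}
\item[(i)] includes some facet but not the opposite one, or
\item[(ii)] is the whole boundary.
\end{itemize}
This is the usual notion, specialized to cubes \cite{EH00}. We call a shelling \emph{proper} if (ii) never occurs. A properly shellable complex in which every face of codimension one lies in at most two facets is a PL ball \cite[Section~4.7]{OM}. By the theorems of Steinitz and of Bruggesser and Mani, a regular cellular $2$-sphere with the intersection property is polytopal and has a shelling which ends with any prescribed facet.

\subsection{Piecewise linear convex functions}
Let $f : \RR^k \to \RR$ be the maximum of finitely many affine functions. Its \emph{subdifferential} $\partial f(x)$ is the convex hull of the gradients of those functions which are \emph{active} at $x$, meaning that they attain the maximum there. The maximal sets on which $\partial f$ is constant are the \emph{cells} of $f$. They are the relatively open cells of a polyhedral subdivision of $\RR^k$. The poset of cells whose closure contains $x$ is dual to the poset of nonempty faces of $\partial f(x)$. Cells of codimension zero and one are called \emph{regions} and \emph{walls}, respectively.

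\section{Cubical polytopes with many edges}
\label{sec:poly}

This section derives Theorem~\ref{thm:poly} from a general construction, which is based on the following notion.

\begin{definition}
A piecewise linear convex function $f$ is called cubical at $x$ if $\partial f(x)$ is a combinatorial cube, of any dimension. It is called cubical if this holds at every point.
\end{definition}

\begin{theorem} \label{thm:constr}
For $i \in \{1,2\}$, let $\Pi_i$ be a polytope of dimension at least two, with $m_i$ facets and at least $M_i \ge 1$ vertices. Set $m = m_1 + m_2$ and $d = \dim \Pi_1 + \dim \Pi_2 + 2$. For every positive integer $L$ there exists a cubical $d$-polytope $P$ such that $2^d$ divides $f_0(P)$ and
\begin{align*}
f_0(P) \ &\le \ 2^{d+m+1} \bigl( L(M_1+M_2) + 6M_1M_2 \bigr), \\
f_1(P) \ &\ge \ 2^{d+m} L \, (2M_1M_2 + M_1m_2 + M_2m_1).
\end{align*}
\end{theorem}

Three lemmas are needed. The first turns functions into polytopes; it is related to the lifted prisms of Schwartz and Ziegler \cite{SZ04}.

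\begin{lemma} \label{lem:polytope}
If a cubical function $f$ on $\RR^{d-1}$ has $\rho$ regions and $\omega$ walls, then there exists a cubical $d$-polytope with $2^d \rho$ vertices and at least $2^d \omega$ edges.
\end{lemma}

\begin{proof}
Choose a simplex, with vertices $c_1,\dots,c_d$, whose interior meets every cell of $f$ and whose faces are transversal to all cells which they meet. Let $A$ be the set of affine functions which agree with $f$ on some region. After adding a constant to $f$, we may assume that $a(c_i) > 0$ for all $a \in A$ and all $i$. Let $P \subset \RR^d$ be the convex hull of the points
\[ (\pm a(c_1), \dots, \pm a(c_d)), \qquad a \in A, \]
with all choices of signs. Clearly, $P$ has dimension $d$.

Consider the face of $P$ on which a nonzero vector $u$ is maximized. By symmetry, we may assume that $u_i \ge 0$ and $\sum u_i = 1$. Let $J = \{ j : u_j = 0 \}$ and $x = \sum u_i c_i$, and let $G$ be the convex hull of the functions in $A$ which are active at $x$. Then $G$ is affinely isomorphic to the cube $\partial f(x)$.

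The map $a \mapsto (a(c_i))_{i \notin J}$ is injective on $G$. Indeed, if two elements have the same image, then their difference vanishes both on the cell of $x$ and on the face of the simplex which carries $x$. By transversality, it vanishes identically. Since $\sum u_i a(c_i) = a(x)$, the face of $P$ under consideration is therefore affinely isomorphic to
\[ \{ (a,y) \in G \times \RR^J : |y_j| \le a(c_j) \text{ for } j \in J \}. \]
The bounds $a(c_j)$ are positive affine functions on $G$, so this polytope is combinatorially equivalent to $G \times I^J$. Thus $P$ is cubical. Its vertices arise exactly when $J = \varnothing$ and $x$ lies in a region, and every wall gives an edge in each of the $2^d$ open orthants.
\end{proof}

\begin{lemma} \label{lem:compose}
Let $f$ be a cubical function on $\RR^k$, let $u : \RR^k \to \RR^l$ be continuous and affine on every region of $f$, and let $F$ be a piecewise linear convex function on $\RR^l$. Suppose that $F$ is cubical at all points within some fixed positive distance from the image of $u$. Then, for generic small $\eta \in \RR^l$ and all sufficiently large $K$, the function
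\[ Kf + F \circ (u+\eta) \]
is convex and cubical. Its cells are the nonempty sets $\sigma \cap (u+\eta)^{-1}(\tau)$, where $\sigma$ and $\tau$ are cells of $f$ and $F$. The codimension of such a cell is the sum of those of $\sigma$ and $\tau$.
\end{lemma}

\begin{proof}
For generic $\eta$, the restriction of $\tilde u = u + \eta$ to every cell $\sigma$ is transversal to every cell $\tau$. The nonempty sets $\sigma \cap \tilde u^{-1}(\tau)$ then form a polyhedral subdivision, with the stated codimensions.

The function $Kf + F \circ \tilde u$ is affine on each of these sets. It bends strictly convexly across a wall which lies inside a region of $f$, because $F$ does so and $\tilde u$ is transversal. For large $K$, it also bends strictly convexly across every wall contained in a wall of $f$. Hence it is convex and has the stated cells.

Let $x \in \sigma \cap \tilde u^{-1}(\tau)$, and let $\sigma'$ and $\tau'$ be cells whose closures contain $\sigma$ and $\tau$. Start from a point of $\sigma'$ near $x$. By transversality, a small translation parallel to $\sigma$ moves its image into $\tau'$, while keeping the point in $\sigma'$. Thus $x$ lies in the closure of $\sigma' \cap \tilde u^{-1}(\tau')$. The poset of cells at $x$ is therefore the product of the posets for $f$ at $x$ and for $F$ at $\tilde u(x)$, and the subdifferential is combinatorially a product of two cubes.
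\end{proof}

The third lemma provides the planar function which produces the layers.

\begin{lemma} \label{lem:planar}
For every positive integer $L$ there exists a cubical function $\Phi(\beta,\gamma)$ on $\RR^2$ with the following properties.
\begin{itemize}
\item[{\rm (a)}] Its gradients on the regions are $(0,0)$, $(\frac12,0)$, the points $(r,0)$ and $(0,r)$ for $r \in \{1,\dots,L\}$, and four points with positive coordinates.
\item[{\rm (b)}] It does not depend on $\beta$ in the halfplane $\beta \le 0$, nor on $\gamma$ in the halfplane $\gamma \le 0$.
\item[{\rm (c)}] For every $r \in \{1,\dots,L\}$ there exists $\theta_r \in (0,1)$ such that $\partial\Phi(\theta_r,\theta_r)$ is the segment from $(r,0)$ to $(0,r)$. Moreover, $\partial\Phi(\theta_r,\xi) = \{(r,0)\}$ and $\partial\Phi(\xi,\theta_r) = \{(0,r)\}$ for all $\xi < \theta_r$.
\end{itemize}
\end{lemma}

\begin{proof}
On the triangle with vertices $(-1,0)$, $(1,0)$, $(0,1)$, consider
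\[ H(x,y) \ = \ \max \{\, 0, \ |x| - 4y + 1, \ 4|x| + 4y - 2 \,\}. \]
Its domains of linearity are five quadrilaterals. The central one has vertices $(0,\frac14)$, $(\pm\frac15,\frac3{10})$, $(0,\frac12)$. The others have vertices
\[ (0,0), \ (1,0), \ (\tfrac15,\tfrac3{10}), \ (0,\tfrac14) \qquad \text{and} \qquad (1,0), \ (0,1), \ (0,\tfrac12), \ (\tfrac15,\tfrac3{10}), \]
or are the mirror images of these two.

In the coordinates $p = (x+1-y)/2$ and $q = y$, the triangle becomes $\{p,q \ge 0, \ p+q \le 1\}$, and $H = 2$ on the side $p+q=1$. Extend $H$ continuously to $T = \{p,q \ge 0, \ p+q \le L\}$ by a piecewise linear function of $p+q$ whose slope increases at every integer. If the first slope is large enough, then the extension is convex. Its domains of linearity are the five quadrilaterals and $L-1$ trapezoids. Let
\[ \Phi_0(\beta,\gamma) \ = \ \max_{(p,q) \in T} \, \bigl( p\beta + q\gamma - H(p,q) \bigr). \]
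The subdifferentials of $\Phi_0$ are the sets of maximizers, which are exactly the faces of this subdivision of $T$. Hence $\Phi_0$ is cubical and satisfies (a).

Let $b$ exceed a Lipschitz constant of $H$. Then every maximizer has $p=0$ when $\beta \le -b$, and $q=0$ when $\gamma \le -b$. The edge from $(r,0)$ to $(0,r)$ is the set of maximizers for some $(\beta,\gamma)$. Since $H$ is constant on this edge, we have $\beta = \gamma$, and this common value exceeds $-b$. Lowering $\gamma$ leaves $(r,0)$ as the only maximizer, and lowering $\beta$ leaves $(0,r)$. Consequently, $\Phi(\beta,\gamma) = a^{-1}\Phi_0(a\beta - b, a\gamma - b)$ has all the required properties for large $a$.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{thm:constr}}. Write
\[ \Pi \ = \ \Pi_1 \times \Pi_2 \ = \ \{ x \in \RR^{d-2} : \lambda_j(x) \ge 0 \text{ for } 1 \le j \le m \}, \]
where the affine functions $\lambda_j$ correspond to the facets. We construct a cubical function of $(x,t) \in \RR^{d-2} \times \RR$ in three steps.

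\medskip
\noindent
\emph{Step 1: Copies of $\Pi$}. For small $\varepsilon > 0$, let
\[ g_0 = t, \qquad g_j = |g_{j-1}| - \varepsilon^j \lambda_j(x) + \eta_j \quad (1 \le j \le m). \]
Start from the function $|t|$ and apply Lemma~\ref{lem:compose} $m$ times, taking the absolute value as $F$ and choosing generic constants with $|\eta_j| < \varepsilon^{m+2}$. This gives a cubical function $f$ whose regions are the nonempty sets
\[ R_s = \{ (x,t) : s_j g_j > 0 \text{ for } 0 \le j \le m \}, \qquad s \in \{-1,1\}^{m+1}. \]

Set $z = \varepsilon^{-m-1}|g_m|$. On $R_s$ we have
\[ |g_m| = \varepsilon^{m+1} z, \qquad |g_{j-1}| = s_j |g_j| + \varepsilon^j \lambda_j(x) - \eta_j, \qquad t = s_0 |g_0|. \]
These equations show that $(x,z)$ are affine coordinates on $R_s$, in which it takes the form
\begin{equation} \label{eq:region}
R_s = \{ (x,z) : z > 0, \ \lambda^s_j(x,z) > 0 \text{ for } 1 \le j \le m \}.
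\end{equation}
Here $\lambda^s_j$ is the affine expression for $\varepsilon^{-j}|g_{j-1}|$ given by the recursion, and it tends coefficientwise to $\lambda_j(x)$ as $\varepsilon \to 0$. In particular, all $2^{m+1}$ regions are nonempty for small $\varepsilon$.

\medskip
\noindent
\emph{Step 2: Subdividing the copies}. Write $x = (x_1,x_2)$, according to the two factors of $\Pi$. For every vertex $v$ of $\Pi_i$, choose an affine function $\alpha_v$ of $x_i$ with $\alpha_v(v) = 1$, in such a way that the caps $\{ x_i \in \Pi_i : \alpha_v(x_i) \ge -1 \}$ are pairwise disjoint. Fix a set $V$ of $M_1$ vertices of $\Pi_1$ and a set $W$ of $M_2$ vertices of $\Pi_2$. Define a map $u : \RR^{d-1} \to \RR^V \times \RR^W$ by the coordinates
\[ \beta_v = \alpha_v(x_1) - z \quad (v \in V), \qquad \gamma_w = \alpha_w(x_2) - z \quad (w \in W). \]
It is continuous, and affine on every $R_s$.

We claim that, for small $\varepsilon$, at every point of $\RR^{d-1}$ at most one $\beta_v$ is at least $-1$. Otherwise, there exist $s$, distinct $v, v' \in V$ and a sequence $\varepsilon \to 0$, together with points $(x,z)$ in the closure of (\ref{eq:region}) at which $\beta_v, \beta_{v'} \ge -1$. A limit point of these would give a point in two caps, which is impossible. So they tend to infinity and, after scaling to unit length, a subsequence converges to a unit vector $(\bar x, \bar z)$ with $\bar z \ge 0$. The linear parts of all $\lambda_j$ are nonnegative at $\bar x$, so $\bar x = 0$ because $\Pi$ is bounded. The inequality $\beta_v \ge -1$ then gives $\bar z \le 0$, a contradiction. This proves the claim, and the same holds for the $\gamma_w$.

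Now let
\[ F(\beta,\gamma) \ = \ \Phi \bigl( \max_{v \in V} \beta_v, \ \max_{w \in W} \gamma_w \bigr). \]
By Lemma~\ref{lem:planar}~(a), $F$ is convex and its number of regions is at most
\[ 1 + M_1 + L(M_1+M_2) + 4M_1M_2 \ \le \ L(M_1+M_2) + 6M_1M_2. \]
Near a point where at most one $\beta_v$ and at most one $\gamma_w$ are nonnegative, part (b) of that lemma shows that $F = \Phi(\beta_v,\gamma_w)$ for some fixed $v$ and $w$. Hence $F$ is cubical there. By the claim, Lemma~\ref{lem:compose} applies. It gives a cubical function $\tilde f = Kf + F \circ (u+\eta)$ with at most
\begin{equation} \label{eq:regions}
2^{m+1} \bigl( L(M_1+M_2) + 6M_1M_2 \bigr)
\end{equation}
regions.

\medskip
\noindent
\emph{Step 3: Counting walls}. In the coordinates $(x,z)$, the map $u$ does not depend on $s$ or $\varepsilon$. We exhibit two kinds of walls by finding points of $\Pi \times (0,\infty)$ at which the relevant conditions hold transversally, so that they persist for small $\varepsilon$ and $\eta$.

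First, let $v \in V$, $w \in W$ and $1 \le r \le L$. Choose $c \in (\theta_r,1)$ and interior points $x_i \in \Pi_i$ with $\alpha_v(x_1) = \alpha_w(x_2) = c$, and set $z = c - \theta_r$. At this point $\beta_v = \gamma_w = \theta_r$, and all other coordinates of $u$ are negative. By Lemma~\ref{lem:planar}~(c), the image lies on the wall of $F$ between the pieces with linear parts $r\beta_v$ and $r\gamma_w$. The function $\beta_v - \gamma_w$ is not constant, so we get a wall of $\tilde f$ inside every $R_s$. This gives $2^{m+1}LM_1M_2$ distinct walls.

Second, let $v \in V$, $1 \le r \le L$ and let $G$ be a facet of $\Pi_2$. Since $G$ is connected and has at least two vertices, the disjoint closed caps do not cover it. Choose $x_2$ in the relative interior of $G$ and outside all caps. Choose an interior point $x_1 \in \Pi_1$ and $z > 0$ with $\beta_v = \theta_r$. All $\gamma_w$ are negative there, so the image lies in the region of $F$ with linear part $r\beta_v$. We get a wall of $\tilde f$ inside the facet of $R_s$ which corresponds to $\Pi_1 \times G$. Each such wall is counted for at most two values of $s$. Together with the symmetric construction, this gives at least $2^m L(M_1m_2 + M_2m_1)$ further walls.

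The theorem follows from these two counts, the bound (\ref{eq:regions}) and Lemma~\ref{lem:polytope}.
\qed

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:poly}}. Suppose that the polytope $P$ of Theorem~\ref{thm:constr} has at most $2^n$ vertices. Since $2^d$ divides $f_0(P)$, repeated capping brings the number of vertices to exactly $2^n$, without loss of edges.

For (a) and (b), let $L$ be the largest integer for which the bound on $f_0(P)$ is at most $2^n$. Provided that $2^{n-m}/(M_1M_2) \to \infty$, we have $L(M_1+M_2) = (1-o(1))2^{n-d-m-1}$ and hence
\begin{equation} \label{eq:degree}
E(d,n) \ \ge \ (1-o(1)) \, 2^{n-1} \cdot \frac{2M_1M_2 + M_1m_2 + M_2m_1}{M_1+M_2}.
\end{equation}

For (a), let $k = \lfloor (n-\sqrt n)/5 \rfloor$. Take a $3k$-gon as $\Pi_1$ and the product of a $2k$-gon with $I^{d-6}$ as $\Pi_2$. Then $m_1 = 3k$ and $m_2 = 2k + 2(d-6)$, and we may take $M_1 = 3k$ and $M_2 = 4k$. The proviso holds, and the fraction in (\ref{eq:degree}) is at least $42k^2/7k = 6k$.

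For (b), let $a = \lfloor (d-2)/4 \rfloor$. Take the duals of cyclic polytopes of dimensions $2a$ and $d-2-2a$, with $\lfloor n/3 \rfloor$ facets each. Both have $\Omega(n^a)$ vertices, so we may take $M_1 = M_2 = \Theta(n^a)$. The proviso holds again, and the fraction is at least $M_1$.

For (c), take $\Pi_1 = \Pi_2 = I^k$ and $M_1 = M_2 = L = 2^k$. Then $d = 2k+2$ and $m = 4k$, and Theorem~\ref{thm:constr} gives $f_0(P) \le 2^{8k+6}$ and $f_1(P) \ge 2^{9k+3}$.
\qed

\section{Cubical spheres with quadratically many faces}
\label{sec:sphere}

Theorem~\ref{thm:sphere} will be deduced from the following statement.

\begin{theorem} \label{thm:ball}
For every sufficiently large integer $M$ there exists a properly shellable cubical $3$-ball with $O(M)$ vertices and $\Omega(M^2)$ edges.
\end{theorem}

We first set up the construction. Let $\Sigma$ be the oriented boundary of the $3$-cube, with its vertices properly colored black and white. For an edge $e$ of $\Sigma$, shared by squares $F$ and $F'$, write $e : F \to F'$ if the black endpoint is on the left when $e$ is crossed from $F$ to $F'$. The three arrows around any vertex form a directed cycle. Every square has two opposite outgoing edges and two opposite incoming edges.

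Assign distinct powers of two $c_e$, independent of $M$, to the twelve edges, and set
\[ m_e = 4(M + c_e), \qquad \ell_v = \sum_{e \ni v} m_e. \]
The eight numbers $\ell_v$ are distinct multiples of $4$ and their differences do not depend on $M$. Hence the least common multiple of any two of them is $\Omega(M^2)$. We may therefore fix an integer $T = \Theta(M^2)$ such that $m_e < T$ for all $e$ and $2T+1$ is smaller than all these least common multiples.

\begin{lemma} \label{lem:congr}
Let $v \ne w$ be vertices of $\Sigma$, let $k$ be an integer with $|k| \le 2T$ and let $\delta, \delta' \in \{-1,0,1\}$. If $k \equiv \delta \pmod{\ell_v}$ and $k \equiv \delta' \pmod{\ell_w}$, then $k = \delta = \delta'$.
\end{lemma}

\begin{proof}
Reduction modulo $4$ gives $\delta = \delta'$. Then $k - \delta$ is a common multiple of $\ell_v$ and $\ell_w$ of absolute value at most $2T+1$, so it is zero.
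\end{proof}

For every vertex $v$ of $\Sigma$, let $Z_v$ be the cycle with vertices $(v,i)$, where $i \in \ZZ/\ell_v\ZZ$. By the definition of $\ell_v$, we may choose residues $p(v,F)$, for the three squares $F$ containing $v$, so that
\[ p(v,F') = p(v,F) + m_e \qquad \text{whenever $v \in e$ and $e : F \to F'$}. \]
For a square $F$ of $\Sigma$ and an integer $0 \le t < T$, let $Q(F,t)$ be the cube $F \times [t,t+1]$, in which the vertex $(v,\tau)$ is labeled by $(v, p(v,F)+\tau) \in Z_v$. Faces are identified with their sets of labels.

Let $C(F,t)$ and $C(F,t+1)$ be the bottom and top squares of $Q(F,t)$. For $e : F \to F'$, let
\[ r(e,s) = \{ (v, p(v,F)+s) : v \in e \}, \]
and let $R(e,s)$ be the square with opposite edges $r(e,s)$ and $r(e,s+1)$ whose other two edges lie on the cycles. Thus $R(e,t)$ is the side of $Q(F,t)$ over $e$, and $R(e,t+m_e)$ is the side of $Q(F',t)$ over $e$.

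The squares $C(F,0)$, together with the squares $R(e,s)$ for $0 \le s < m_e$, form a sphere with eight holes, bounded by the cycles $Z_v$. It arises from $\Sigma$ by pulling the squares apart and inserting a strip of $m_e$ squares across every edge $e$. Fill each of seven holes by a new vertex, joined to every other vertex of its boundary cycle. The result is a quadrangulated disc $\dD$.

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:ball}}. Let $\bB$ consist of the prism $\dD \times I$, whose top is identified with $\dD$, and the $6T$ cubes $Q(F,t)$. It has $2(7 + \sum_v \ell_v) = O(M)$ vertices.

We first verify the intersection property. A cube $Q(F,t)$ meets each $Z_v$ with $v \in F$ in one edge. So if all common vertices of $Q(F,t)$ and $Q(F',t')$ lie on one cycle, then they form a common face. Suppose instead that there are common vertices on two cycles. Then either $F = F'$ or, after possibly interchanging the cubes, $F \cap F'$ is an edge $e : F \to F'$. Set $k = t'-t$ in the first case and $k = t' + m_e - t$ in the second. Lemma~\ref{lem:congr} gives $k \in \{-1,0,1\}$. Hence the intersection is the common face
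\[ (F \cap F') \times \bigl( [t,t+1] \cap [t+k,t+k+1] \bigr) \]
of $Q(F,t)$ and $Q(F',t')$.

Every square of $\dD$ outside the filled holes is a face of one of these cubes, since $m_e < T$. A square inside a hole consists of the new vertex and three consecutive vertices of one cycle. It meets any $Q(F,t)$, and any other such square, in a common edge, a vertex or not at all. It follows that $\dD$ and $\bB$ have the intersection property.

The same description of intersections shows that every square of $\bB$ lies in at most two cubes. Indeed, $C(F,t)$ lies only in $Q(F,t-1)$ and $Q(F,t)$, and for $e : F \to F'$ the square $R(e,s)$ lies only in $Q(F',s-m_e)$ and $Q(F,s)$. Here a cube with negative index is to be replaced by a cube of $\dD \times I$, and one with index at least $T$ is to be omitted.

Filling the eighth hole by a single $2$-cell gives a $2$-sphere with the intersection property. By Section~\ref{sec:shell}, $\dD$ is therefore properly shellable, and so is $\dD \times I$. Continue such a shelling with the cubes $Q(F,t)$, in order of increasing $t$. When $Q(F,t)$ is added, its bottom and its two sides over the outgoing edges of $F$ are already present, by the previous paragraph.

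Every face of $Q(F,t)$ outside these three squares contains one of the two top edges $r(e,t+m_e+1)$, where $e : F'' \to F$ is incoming. By Lemma~\ref{lem:congr}, such an edge does not lie in $\dD$, and the only other cubes which can contain it are
\[ Q(F,t+1), \qquad Q(F'',t+m_e), \qquad Q(F'',t+m_e+1). \]
All of these come later. Thus $Q(F,t)$ is attached along exactly three squares, which include its bottom but not its top. The ordering is a proper shelling, so $\bB$ is a ball. Each of the $6T$ cubes contributes two new edges.
\qed

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:sphere}}. The upper bound is (\ref{eq:upper}). For the lower bound, let $\bB_3 = \bB$ and $\bB_{k+1} = \bB_k \times I$. Each $\bB_k$ is a properly shellable cubical $k$-ball. The cubical $d$-sphere $\partial \bB_{d+1}$ has $2^{d-2}f_0(\bB) = O(M)$ vertices and contains a copy of $\bB$, so it has $\Omega(M^2)$ edges. Every edge lies in a $j$-dimensional face, and such a face has $j2^{j-1}$ edges. Hence $f_j = \Omega(M^2)$ for $1 \le j \le d$.

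It remains to prove shellability. The $2$-sphere $\partial\bB_3$ is shellable. Assuming that $\partial\bB_k$ is shellable, list the facets of $\partial\bB_{k+1}$ in three groups:
\begin{itemize}
\item[$\bullet$] those of $\bB_k \times \{0\}$, in the order of a proper shelling;
\item[$\bullet$] the cubes $G \times I$, where $G$ runs through a shelling of $\partial\bB_k$;
\item[$\bullet$] those of $\bB_k \times \{1\}$, in the reverse order of the proper shelling.
\end{itemize}
A cube $G \times I$ is attached along a union of facets which includes $G \times \{0\}$ but not $G \times \{1\}$.

For the last group, let $Q$ be a cube of $\bB_k$ and let $A$ be its intersection with its predecessors in the proper shelling. The relative interior of $A$ lies in the interior of the ball formed by $Q$ and these predecessors. So it meets neither $\partial\bB_k$ nor any later cube. On the other hand, every facet of $Q$ not in $A$ lies in $\partial\bB_k$ or in a later cube. Thus $Q \times \{1\}$ is attached along exactly the facets not in $A$. They satisfy condition (i) of Section~\ref{sec:shell}, or condition (ii) when $A$ is empty.
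\qed

\section{Closing remarks}
\label{sec:rem}

We end with some consequences and with the parts of the problem which remain open.

\medskip
\textbf{a}. In a cubical polytope, $f_j \ge f_1/(j2^{j-1})$ for $1 \le j < d$. By Theorem~\ref{thm:poly}~(b), the conjectured bound $\binom{n}{j}2^{n-j}$ on $f_j$ therefore fails by an unbounded factor for every $1 \le j < \lfloor (d-2)/4 \rfloor$. Our construction does not decide whether neighborly cubical polytopes maximize the number of facets. It also leaves open the conjecture for polytopes of dimension four, five and six.

\textbf{b}. The polytopes of Theorem~\ref{thm:poly}~(c) have unbounded dimension, and in fixed dimension our gain is a power of $\log N$. Do there exist $d$ and $c > 0$ such that cubical $d$-polytopes with $N$ vertices can have $N^{1+c}$ facets, for arbitrarily large $N$? By Theorem~\ref{thm:sphere}, no subquadratic upper bound can follow from shellability alone.

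\textbf{c}. In the normalization of \cite{Ath21}, the cubical $h$-vector of a $d$-dimensional complex satisfies $1 + h_1 = 2^{-d}f_0$ and $h_1 + h_2 = 2^{-d}(2f_1 - df_0)$. Theorem~\ref{thm:sphere} thus shows that the largest value of $h_2$, for shellable cubical spheres with a given upper bound on $h_1$, grows quadratically in that bound, as it does in the simplicial case. It would be interesting to find the best constant.

\end{document}
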